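\documentclass[10pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\diag}{diag}

\title{Number of 1-factorizations of regular graphs\\ of at least polylogarithmic degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A $d$-regular graph on $n$ vertices has at most $((1+o(1))d/e^2)^{dn/2}$ partitions into perfect matchings, or $1$-factorizations. Ferber, Jain and Sudakov proved a matching lower bound for even $n$ and $d\ge n/2+\varepsilon n$, and asked whether it holds for all $d\ge 2\lceil n/4\rceil-1$. We show that it does, and that density is not needed. If $d\ge(\log n)^C$, where $C$ is an absolute constant, then every $d$-regular graph on $n$ vertices has either no $1$-factorization or $((1\pm d^{-1/C})d/e^2)^{dn/2}$ of them.
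\end{abstract}

\section{Introduction}

All graphs in this paper are simple. A \emph{$1$-factorization} of a graph is a partition of its edges into perfect matchings. For a $d$-regular graph, this is the same as a proper $d$-edge-coloring up to a permutation of the colors. The bound of Kahn--Lov\'asz and Alon--Friedland \cite{AF} on the number of perfect matchings shows (see also \cite{LL}) that a $d$-regular graph on $n$ vertices has at most
\begin{equation}\label{eq:upper}
\prod_{k=1}^d (k!)^{n/2k}=\left(\left(1+O\left(\frac{\log^2d}{d}\right)\right)\frac d{e^2}\right)^{dn/2}
\end{equation}
$1$-factorizations. For bipartite graphs, permanent estimates give a lower bound of the same form \cite{Sch}. A non-bipartite regular graph may have no $1$-factorization, and it is NP-complete to decide whether it has one \cite{Hol,LG}. For dense graphs, existence was settled by Csaba, K\"uhn, Lo, Osthus and Treglown.

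\begin{theorem}[\cite{CKLOT}]\label{thm:cklot}
If $n$ is even and sufficiently large and $d\ge2\lceil n/4\rceil-1$, then every $d$-regular graph on $n$ vertices has a $1$-factorization.
\end{theorem}

The degree bound is sharp. Recently, Chen, Folz and Shan \cite{CFS} showed that $d\ge2\lfloor n/10\rfloor$ suffices for large $n$ under the necessary condition that at least $d$ edges leave every vertex set of odd size.

As for counting, Cameron \cite{Cam} came within a factor $4$ of the base in \eqref{eq:upper} for complete graphs, and Ferber and Jain \cite{FJ} came within a factor $2$ for good spectral expanders. Ferber, Jain and Sudakov \cite{FJS} obtained the lower bound $((1-n^{-1/C})d/e^2)^{dn/2}$ for all $d$-regular graphs of large even order with $d\ge(1/2+n^{-1/C})n$. They asked for such a bound in the whole range of Theorem~\ref{thm:cklot}. The analogous problem for $2$-factorizations, which always exist when $d$ is even, was solved by Lee \cite{Lee}.

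We prove that a single $1$-factorization already forces the largest possible number, even in very sparse graphs.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that the following holds for all sufficiently large $n$ and all $d\ge(\log n)^C$. If a $d$-regular graph $G$ on $n$ vertices has a $1$-factorization, then it has at least
$$\left(\left(1-d^{-1/C}\right)\frac d{e^2}\right)^{dn/2}$$
distinct $1$-factorizations.
\end{theorem}

Together with \eqref{eq:upper} and the existence results above, this answers the question from \cite{FJS} and keeps a polynomial error term.

\begin{corollary}
Let $n$ be even and sufficiently large. Every $d$-regular graph on $n$ vertices with $d\ge2\lceil n/4\rceil-1$ has $((1\pm d^{-1/C})d/e^2)^{dn/2}$ distinct $1$-factorizations. The same holds for $d\ge2\lfloor n/10\rfloor$ if at least $d$ edges leave every vertex set of odd size.
\end{corollary}

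\begin{remark}
Theorem~\ref{main} assumes no expansion or connectivity, and its proof does not use \cite{CKLOT} or \cite{CFS}. We have not been able to replace $(\log n)^C$ by a large constant; see Section~\ref{sec:end}.
\end{remark}

\noindent\textbf{Proof outline}: We cut $G$ into expanding pieces which contain almost all of its edges. An entropy inequality allows us to treat one piece at a time, with the rest of $G$ already colored. However, we cannot keep the outside coloring fixed. For example, blow up each vertex of a long even cycle to $d/2$ vertices, and use only $d/2$ colors between one pair of consecutive parts. Every other edge is then confined to half of the colors, and a factor of about $2^{dn/2}$ is lost.

Instead, we repeatedly replace the current partial coloring by a uniformly random one among those reachable by swapping Kempe chains. This costs nothing in the count. Moreover, every chain has just two ends, so the missing colors become quasirandom whatever the rest of $G$ looks like. Hence we can color almost all of the piece greedily, with the right number of choices for each edge. To finish, we confine the uncolored edges to fewer and fewer vertices and colors, until they form a regular bipartite graph whose vertices all miss the same colors.

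The division into a counting phase and a completion which ends in a regular bipartite graph follows \cite{FJ,FJS}. The shrinking step is a form of the cover-down step of iterative absorption \cite{BGKLMO}. Coloring outside the pieces, balancing the missing colors and then extending inside is also the scheme of the existence proof in \cite{CFS}.

\section{Auxiliary results}

Throughout, $n$ is large, all graphs have at most $n$ vertices, and implicit constants are absolute. For a vector $f$ and a set $T$ we write $f(T)=\sum_{v\in T}f(v)$. Quotients of vectors are taken coordinatewise.

\subsection{Probabilistic tools}

An event holds \emph{whp} if it has probability $1-n^{-\omega(1)}$, conditioned on everything exposed before the experiment at hand. We use only polynomially many such events, and take union bounds over them without comment.

We use the standard inequalities of Chernoff, Hoeffding and Azuma, including their versions for sampling without replacement and for random permutations (see \cite{JLR}). In particular, if $X_1,X_2,\ldots\in[0,b]$ are exposed in turn and their conditional means always sum to at most $\mu$, then whp
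\begin{equation}\label{eq:chernoff}
\textstyle\sum_iX_i\le2\mu+b\log^2n.
\end{equation}
The same bound holds for a sample without replacement whose sum has mean at most $\mu$. We also need the matrix Hoeffding inequality, where $\|\cdot\|$ is the operator norm.

\begin{lemma}[{\cite[Theorem 1.3]{Tropp}}]\label{lem:tropp}
Let $A_i$ be real symmetric $N\times N$ matrices, and let $\xi_i\in[-1,1]$ be independent random variables of mean zero. Then $\Pr[\|\sum\xi_iA_i\|\ge t]\le2N\exp\left(-t^2/(8\|\sum A_i^2\|)\right)$.
\end{lemma}

\subsection{Expanders and their induced subgraphs}

\begin{definition}
A graph is a \emph{$(\Delta,\gamma)$-expander} if its maximum degree is at most $\Delta$ and every cut $(T,\overline T)$ has at least $\gamma\Delta\min(|T|,|\overline T|)$ edges. In particular, its minimum degree is at least $\gamma\Delta$. A bipartite graph with positive edge weights is \emph{$(\zeta,\gamma)$-good} if all weighted degrees are $1\pm\zeta$ and every cut $(T,\overline T)$ has weight at least $\gamma\min(|T|,|\overline T|)$.
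\end{definition}

\begin{lemma}\label{lem:good}
Let $B$ be $(\zeta,\gamma)$-good, where $\zeta\le\gamma/10$.
\begin{enumerate}[(a)]
\item If vertices and edges are deleted so that each remaining vertex loses weight at most $\zeta$, then the result is $(2\zeta,\gamma-\zeta)$-good.
\item Let $\zeta^2\Delta\ge\log^2n$. Keep the edges independently, an edge of weight $x$ with probability $(1\pm\zeta)\Delta x$. Then whp the kept edges, each with weight $1/\Delta$, form a $(4\zeta,\gamma/2)$-good graph.
\item If the two sides of $B$ have the same size, then $B$ has a perfect matching.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), a cut with smaller side $T$ loses weight at most $\zeta|T|$. In (b), the degrees are concentrated by Chernoff's inequality. A cut with smaller side of size $t$ fails with probability $\exp(-\Omega(\gamma\Delta t))$, and there are at most $n^t$ such cuts.

For (c), let the sides be $A_1,A_2$, and suppose that $X\subseteq A_1$ has neighborhood $Y$ with $|Y|<|X|$. Put $T=X\cup Y$. The weight of $(T,\overline T)$ equals $\deg(Y)-\deg(X)\le\zeta|T|$. It also equals $\deg(A_1\setminus X)-\deg(A_2\setminus Y)\le\zeta|\overline T|$. This is impossible, so Hall's condition holds.
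\end{proof}

For a graph $H$ without isolated vertices, let $M$ be the matrix with $M_{uv}=(d_H(u)d_H(v))^{-1/2}$ for edges $uv$ and zeros elsewhere, so that $\|M\|=1$. Define a seminorm on $\mathbb R^{V(H)}$ by
$$\|g\|_H=\max\Big\{\max_u\frac{|g(N_H(u))|}{d_H(u)},\ \|M\diag(g)M\|\Big\}.$$
A \emph{noise} is a random vector $\sum_i\xi_iw_i$, where the $w_i$ are fixed $\{0,\pm1\}$-vectors with disjoint supports of size at most $4$, and the $\xi_i\in[-1,1]$ are independent with mean zero.

\begin{lemma}\label{lem:noise}
Let $f$ be a noise. For a fixed set $T$, whp $|f(T)|\le\sqrt{|T|}\log n$. For a fixed graph $H$ of minimum degree $\delta$ and a fixed $p\in[\pi,1]^{V(H)}$, whp $\|f/p\|_H\le\log n/(\pi\sqrt\delta)$.
\end{lemma}
\begin{proof}
The scalar bounds follow from Hoeffding's inequality. Let $m_v$ be the columns of $M$, so $\|m_v\|^2\le1/\delta$. Then $M\diag(f/p)M=\sum\xi_iA_i$, where $A_i=\sum_vw_i(v)p_v^{-1}m_vm_v^{\top}$ has at most four nonzero summands. By operator convexity of the square,
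$$\sum_iA_i^2\preceq\frac4{\pi^2\delta}\sum_vm_vm_v^{\top}=\frac4{\pi^2\delta}M^2 .$$
Now apply Lemma~\ref{lem:tropp}.
\end{proof}

\begin{lemma}\label{lem:sample}
Let $H$ be a bipartite $(\Delta,\gamma)$-expander on at least three vertices, and let $\zeta=o(\gamma^2)$. Let $p\in[\pi,1]^{V(H)}$ satisfy $p_v=(1\pm\zeta)t\,d_H(v)$ for some $t>0$ and all $v$. If $V\subseteq V(H)$ satisfies $\|(\one_V-p)/p\|_H\le\pi\zeta^2$, then $H[V]$, with weights $(d_H(u)d_H(v)p_up_v)^{-1/2}$, is $(O(\zeta),\gamma^2/5)$-good.
\end{lemma}
\begin{proof}
Put $g=\one_V/p$ and $\Lambda=\diag(g)$. The matrix of weights, padded with zeros, is $B=\Lambda^{1/2}M\Lambda^{1/2}$. The weighted degree of $u\in V$ is
$$\frac1{d_H(u)}\sum_{v\in N_H(u)}g(v)\sqrt{\frac{p_v/d_H(v)}{p_u/d_H(u)}}=1\pm O(\zeta).$$
We have $\|M\Lambda M-M^2\|\le\pi\zeta^2$, and hence $\|B^2-\Lambda^{1/2}M^2\Lambda^{1/2}\|\le\zeta^2$. The matrices $\Lambda^{1/2}M^2\Lambda^{1/2}$ and $M\Lambda M$ have the same spectrum. Writing $\lambda_i$ for the $i$th largest eigenvalue, Weyl's inequality gives $\lambda_3(B^2)\le\lambda_3(M^2)+2\zeta^2$.

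The spectra of $B$ and $M$ are symmetric about zero, so this says that $\lambda_2(B)^2\le\lambda_2(M)^2+2\zeta^2$. Cheeger's inequality (see \cite{Chung}) gives $\lambda_2(M)\le1-\gamma^2/2$. Thus the second smallest Laplacian eigenvalue $\mu$ of the weighted graph $H[V]$ is at least $\gamma^2/2-O(\zeta)$. Every cut $(T,V\setminus T)$ has weight at least $\mu|T||V\setminus T|/|V|$, which proves the lemma.
\end{proof}

\subsection{Partitioning into pieces}

From now on, $G$ is a $d$-regular graph on $n$ vertices and $n$ is even. For $v\in D\subseteq V(G)$, let $d_D(v)$ be the degree of $v$ in $G[D]$, and call $v$ \emph{deep} if $d_D(v)\ge0.6d$.

\begin{definition}
A nonempty set $D$ is an \emph{$\varepsilon$-piece} if
\begin{enumerate}[(P1)]
\item $G[D]$ is a $(d,\varepsilon)$-expander;
\item $d_D(v)\ge0.42d$ for all $v\in D$;
\item every $v\in D$ is deep or has at least $0.1d$ deep neighbors in $D$.
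\end{enumerate}
\end{definition}

We combine the usual expander decomposition (see, e.g., \cite{KVV}) with a potential function.

\begin{lemma}\label{lem:pieces}
For every $\varepsilon>0$ there are disjoint $\varepsilon$-pieces $D_1,D_2,\ldots$ such that all but $O(\varepsilon dn\log n)$ edges of $G$ lie inside them.
\end{lemma}
\begin{proof}
We maintain a family of disjoint sets, starting with $\{V(G)\}$. If a set fails (P1), we split it along a violating cut. If a vertex violates (P2) or (P3), we delete it. For $v$ in a current set $D$, put $x_v=1-d_D(v)/d$, and let $\Psi=\sum_v(x_v+\min(x_v,0.4))$, summed over the surviving vertices. Initially $\Psi=0$.

A split with smaller side $T$ increases $\Psi$ by at most $4\varepsilon|T|$. Each vertex is on the smaller side at most $\log_2n$ times, so the total increase is at most $4\varepsilon n\log_2n$. Deleting a violator of (P2) removes a term of size at least $0.98$ and adds at most $0.84$ to the other terms. For (P3) these numbers are $0.8$ and $0.6+0.1$. So every deletion lowers $\Psi$ by at least $0.1$. Hence there are $O(\varepsilon n\log n)$ deletions, and at the end $\sum x_v\le\Psi=O(\varepsilon n\log n)$.
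\end{proof}

\subsection{Shuffling a partial coloring}

A \emph{coloring} is a proper partial edge-coloring of $G$ with colors from $[d]$. We write $H$ for the current graph of uncolored edges, and regard it as a graph on a specified set $D$. Let $V_c\subseteq D$ be the set of vertices at which the color $c$ is missing. Note that $v$ misses exactly $d_H(v)$ colors.

A \emph{palette} is a set $Q\subseteq[d]$. Its size $q$ will always exceed a large fixed power of $\log n$. Relative to $Q$, put
$$S_v=\{c\in Q:v\in V_c\},\qquad p_v=|S_v|/q,$$
and call $S_u\cap S_v$ the \emph{list} of $uv$.

For two colors $a,b$, the maximal paths colored with $a$ and $b$ join the vertices of $V_a\triangle V_b$ in pairs. We call them \emph{$ab$-chains}; they may run anywhere in $G$. The \emph{vector} $w$ of a chain is the restriction of $\one_{V_a}-\one_{V_b}$ to its two ends. \emph{Swapping} $a$ and $b$ on the chain subtracts $w$ from $\one_{V_a}$ and adds it to $\one_{V_b}$, so the vector of the chain changes sign. A swap does not change $H$, and if $a,b\in Q$ it does not change $p$. A \emph{move} colors one edge, uncolors one edge, or swaps one chain.

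We also carry a \emph{sign function} $s$ on $D$. Either $s\equiv0$, or $s=\pm1$ on the two sides of a bipartition of $H$. A color $c$ is \emph{balanced} if $s(V_c)=0$. Coloring an edge of $H$ changes no $s(V_c)$. Unless stated otherwise, all colors are assumed to be balanced.

The \emph{charge} of a chain with vector $w$ is $\langle s,w\rangle\in\{0,\pm2\}$. If $a$ and $b$ are balanced, we can match the $ab$-chains of charge $2$ with those of charge $-2$. A \emph{link} is then a matched pair of chains or a single chain of charge $0$, and its vector is the sum of the vectors of its chains. Swapping all chains of a link keeps $a$ and $b$ balanced.

\begin{definition}
Suppose that the colors of $Q$ are balanced. Consider all colorings which can be reached by a sequence of swaps with colors in $Q$, and in which the colors of $Q$ are balanced. To \emph{shuffle} $Q$ is to pass to one of them, chosen uniformly at random.
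\end{definition}

\begin{lemma}\label{lem:shuffle}
After a shuffle of $Q$ the following hold.
\begin{enumerate}[(a)]
\item For each $c\in Q$, the conclusions of Lemma~\ref{lem:noise} hold for $f=\one_{V_c}-p$.
\item Call a pair $u\ne v$ \emph{bad} if $\big||S_u\cap S_v|-p_up_vq\big|>q^{0.9}$. Whp every vertex lies in at most $3q^{0.1}$ bad pairs.
\end{enumerate}
\end{lemma}
\begin{proof}
After the shuffle, form the links for every pair of colors using a uniformly random matching. Fix a family of disjoint pairs of colors. Swapping a link of one of these pairs changes neither their chains nor the number of possible matchings, and their links remain links. So the resulting coloring, with these links, has the same probability as before. Hence, given these links and the coloring up to such swaps, the signs of the link vectors are independent and uniform.

In particular, $w_{ab}=\one_{V_a}-\one_{V_b}$ is conditionally a noise. Since $\one_{V_c}-p=\frac1q\sum_{b\in Q}w_{cb}$, part (a) follows from the triangle inequality.

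For (b) we use the identity
$$|S_u\cap S_v|-p_up_vq=\frac1q\sum_{a<b}w_{ab}(u)w_{ab}(v).$$
Let $\ell(u,v)$ be the number of pairs of colors for which $u$ and $v$ are ends of the same link. Split the pairs of colors into at most $q$ families of disjoint pairs. Within a family, the nonzero terms not counted by $\ell(u,v)$ are conditionally independent uniform signs. So whp the absolute value of the right side is at most $\ell(u,v)/q+\sqrt q\log n$. A bad pair therefore has $\ell(u,v)\ge q^{1.9}/2$, whereas $\sum_{v\ne u}\ell(u,v)\le3\binom q2$.
\end{proof}

\subsection{Coloring a prescribed subgraph}

A coloring is \emph{open} for $Q$ if every uncolored edge has a list of size at least $q^{0.8}$. It is \emph{mixed} if
\begin{equation}\label{eq:mixed}
|S_u\cap S_v|=p_up_vq\pm3q^{0.9}
\end{equation}
holds for every uncolored edge $uv$ and also, for each $u$, for all but $6q^{0.1}$ other vertices $v$.

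\begin{lemma}\label{lem:mix}
Suppose that the coloring is open for $Q$ and $p_v\ge q^{-0.02}$ for all $v\in D$. By two shuffles, and by coloring from $Q$ a graph of maximum degree $O(q^{0.1})$, we can whp make it mixed. Moreover, for a fixed set $T\subseteq D$ with $|T|\le q$, whp $|V_c\cap T|=p(T)\pm q^{0.7}$ for all $c\in Q$ at the end.
\end{lemma}
\begin{proof}
Split $Q$ at random into halves $Q_1,Q_2$. Whp every $v$ misses a fraction $p_v\pm q^{-0.4}$ of each half, and every uncolored edge has at least $q^{0.8}/3$ colors of $Q_2$ in its list.

Shuffle $Q_1$, and greedily color from $Q_2$ the uncolored edges which are bad pairs. Every remaining edge has at least $q^{0.96}/3$ colors of $Q_1$ in its list. Now shuffle $Q_2$, and give the uncolored edges which are bad pairs, in turn, uniformly random available colors of $Q_1$. By Lemma~\ref{lem:shuffle}(b), we have colored $O(q^{0.1})$ edges at each vertex. Every pair which was bad in neither shuffle satisfies \eqref{eq:mixed}.

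By Lemma~\ref{lem:shuffle}(a), $|V_c\cap T|=p(T)\pm O(q^{0.6})$ just after the half containing $c$ is shuffled. In the last step, $O(q^{1.1})$ edges meeting $T$ are colored, and each receives $c$ with conditional probability at most $q^{-0.9}$. By \eqref{eq:chernoff}, this changes $|V_c\cap T|$ by $O(q^{0.2})$.
\end{proof}

\begin{lemma}\label{lem:greedy}
Suppose that the coloring is open for $Q$, and that $F\subseteq G[D]$ satisfies $|S_v|-d_F(v)\ge q^{0.99}$ for all $v\in D$. Using $O(q^{0.1})$ shuffles and only colors of $Q$, we can whp reach a mixed coloring in which all of $F$ is colored. The newly colored edges are of two kinds.
\begin{enumerate}[(a)]
\item The edges of $F$ are visited in an order depending only on $F$ and $q$. If $uv$ is uncolored at its turn, it receives a uniformly random color from its list, which then has size $|S_u||S_v|/q\pm O(q^{0.9})$.
\item All other newly colored edges form a graph of maximum degree $O(q^{0.2})$.
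\end{enumerate}
\end{lemma}
\begin{proof}
Since $\Delta(F)\le q$, we can split $F$ into at most $2q$ matchings, and group them into $O(q^{0.1})$ graphs of maximum degree at most $q^{0.9}$. Color these graphs one after another as in (a). Apply Lemma~\ref{lem:mix} before each of them and after the last; this accounts for (b). At all times $|S_v|\ge q^{0.99}-O(q^{0.2})$. Between two applications of Lemma~\ref{lem:mix}, each $S_v$ loses at most $q^{0.9}$ colors. So by \eqref{eq:mixed}, every uncolored edge has a list of size $|S_u||S_v|/q\pm O(q^{0.9})\ge q^{0.98}/2$, and the coloring stays open.
\end{proof}

\subsection{Completion}

\begin{definition}
A coloring is a \emph{$(q,\phi,\eta)$-state} if
\begin{enumerate}[(S1)]
\item $H$ is a bipartite $(q,\phi)$-expander on $D$ with minimum degree at least $(1-\eta)q$;
\item $s=\pm1$ on the two sides of $H$, and all colors are balanced;
\item all missing colors lie in a palette $Q$ of size $q$, and every edge of $H$ has a list of size at least $\phi^2q/2$.
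\end{enumerate}
\end{definition}

The next proposition is proved in Section~\ref{sec:completion}.

\begin{proposition}\label{prop:completion}
There is an absolute constant $\kappa>0$ such that the following holds whenever $d^{-\kappa}\le\phi\le1/\log n$. A $(d,\phi,1)$-state can whp be turned into a coloring of all edges of $G$ by $O(d^{0.1})$ shuffles and $O(e(H)\log n)$ moves.
\end{proposition}

\section{Proof of Theorem~\ref{main}}

Let $C$ be large in terms of $\kappa$, and put $\varepsilon=d^{-4/C}$, so that $\varepsilon\le\log^{-4}n$. Let $Z$ be the number of proper $d$-edge-colorings of $G$.

Fix an $\varepsilon$-piece $D$. Let $N=|D|$, let $\partial D$ be the number of edges leaving $D$, and let $\Gamma_D$ be the set of edges of $G[D]$ with a deep end. Let $Z_D$ be the number of proper $d$-edge-colorings of $G-\Gamma_D$. We will show that
\begin{equation}\label{eq:local}
Z\ \ge\ Z_D\left(\frac d{e^2}\right)^{dN/2}n^{-O(m)},\qquad\text{where }m=\partial D+\varepsilon dN\log n.
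\end{equation}
Stage 1 gives a random procedure which turns a coloring of $G-\Gamma_D$ into one of $G$. Stage 2 deduces \eqref{eq:local}, and Stage 3 combines the pieces.

\medskip\noindent\textbf{Stage 1:} A maximum cut of $G[D]$ contains at least half of the edges of every cut of $G[D]$. Keep each of its edges with probability $\varepsilon$. As in Lemma~\ref{lem:good}(b), some outcome $H_0$ has maximum degree at most $2\varepsilon d$ and is a bipartite $(d,\varepsilon^2/4)$-expander on $D$. Fix $H_0$, and put $F=G[D]-H_0$. Start from any proper $d$-edge-coloring of $G-\Gamma_D$, with $Q=[d]$ and $s\equiv0$.

\begin{enumerate}[{Step} 1.]
\item By (P3), $p_v\ge0.1$ on $D$. Shuffle $Q$, and uncolor every edge of $G[D]-\Gamma_D$ which is not a bad pair. This takes $O(\partial D)$ moves, since at most $\partial D/(0.4d)$ vertices of $D$ are not deep. An edge of $G[D]$ which was not bad has a list of size at least $0.01d-d^{0.9}$. Moreover, now $|S_v|\ge d_D(v)-3d^{0.1}$ for all $v\in D$. By (P2), every $uv\in\Gamma_D$ therefore has $|S_u|+|S_v|\ge1.01d$, and so has a list of size at least $0.01d$. Thus the coloring is open.

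\item Apply Lemma~\ref{lem:greedy} to $F$. This is possible because $|S_v|-d_F(v)\ge\varepsilon^2d/4-3d^{0.1}\ge d^{0.99}$. Afterwards the coloring is open, and $H$ is $H_0$ minus a graph of maximum degree $O(d^{0.2})$.

\item Now let $s=\pm1$ on the sides of $H_0$. We have to balance the colors. The numbers $s(V_c)$ are even, since $n$ is even, and their sum is $\sum_vs(v)d_H(v)=0$. At least $(s(V_a)-s(V_b))/2$ of the $ab$-chains have charge $2$, and swapping one of them moves two units from $s(V_a)$ to $s(V_b)$. Hence any set of colors on which $s(V_c)$ sums to zero can be balanced by at most $e(H)$ swaps within that set.

Order the colors cyclically at random. Whp every interval of length $\lfloor d/2\rfloor$ and its complement can serve as $Q_1,Q_2$ in the proof of Lemma~\ref{lem:mix}, even if two colors are altered. Some such interval $Q_1$ has $\sum_{c\in Q_1}s(V_c)\ge0$, while the sum over the next interval $Q_1-a+b$ is at most $0$. By swapping $ab$-chains we make the sum over $Q_1$ zero. The sum over its complement $Q_2$ is then zero as well.

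Follow the proof of Lemma~\ref{lem:mix}, balancing each $Q_i$ just before it is shuffled. The result is mixed, and so it is a $(d,\varepsilon^2/5,1)$-state.

\item Color the remaining edges by Proposition~\ref{prop:completion}.
\end{enumerate}

We abort if any of the required events fails. From every start, the procedure succeeds with probability at least $1/2$.

\medskip\noindent\textbf{Stage 2:} Let $e_1,e_2,\ldots$ be the order of $F$ in Step 2; it does not depend on the starting coloring. Call the operations of kind (a) in Step 2 \emph{free}. In a successful run, all but $O(d^{0.2}N)=O(m)$ edges of $F$ are colored by free operations. The other operations are $O(m)$ moves and $O(d^{0.1})$ shuffles.

Let $d_j(v)$ be the degree of $v$ in $G[D]-\{e_1,\dots,e_{j-1}\}$, so $d_j(v)\ge\varepsilon^2d/4$. At the turn of $e_j$, every vertex has $|S_v|\ge d_j(v)-O(d^{0.2})$. Hence a free operation on $e_j=uv$ chooses among at least
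$$a_j=(1-\varepsilon)\,d_j(u)d_j(v)/d$$
colors. Note that $a_j\le d$. The product telescopes at each vertex:
$$\prod_ja_j=\left(\frac{1-\varepsilon}d\right)^{e(F)}\prod_{v\in D}\frac{d_D(v)!}{d_{H_0}(v)!}\ \ge\ \left(\frac{1-\varepsilon}d\right)^{dN/2}\frac{(d!)^N}{d^{\,\partial D+2\varepsilon dN}}\ \ge\ \left(\frac d{e^2}\right)^{dN/2}n^{-O(m)}.$$

The \emph{transcript} of a run lists its operations in order. For a move it records the type, together with the edge and its color, or the two colors and an end of the chain. For a shuffle it records the palette and which of the two sign functions is used. For a free operation it records only the index $j$. The free operations come in a fixed order, with $O(m)$ omissions. Since $N\ge0.42d$, the number of transcripts of successful runs is at most $n^{O(m)}2^{O(d^{1.1})}=n^{O(m)}$.

Fix a transcript and one of its entries. Given the past and given that this is the next entry, the probability of passing from a coloring $\chi$ to $\chi'$ is at most $K(\chi,\chi')$, defined as follows.
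\begin{itemize}
\item For a move, $K$ is the indicator that it takes $\chi$ to $\chi'$.
\item For a shuffle, $K$ is its transition matrix, which is symmetric.
\item For a free operation, $K$ is $1/a_j$ times the indicator that $\chi'$ extends $\chi$ by coloring $e_j$.
\end{itemize}
For every $\chi'$, the sum $\sum_\chi K(\chi,\chi')$ is at most $1$ in the first two cases and at most $1/a_j$ in the third.

The probability of a given sequence of colorings with this transcript is at most the product of the corresponding values of $K$. Sum this product over the starting coloring, then over the next coloring, and so on. Finally, sum over the $Z$ possible outputs and over all transcripts. This gives $Z_D/2\le Z\,n^{O(m)}/\prod_ja_j$, which proves \eqref{eq:local}.

\medskip\noindent\textbf{Stage 3:} Take the pieces $D_i$ from Lemma~\ref{lem:pieces}, and write $\Gamma_i=\Gamma_{D_i}$. Then $\sum|D_i|\ge n-O(\varepsilon n\log n)$ and $\sum\partial D_i=O(\varepsilon dn\log n)$. By assumption $Z\ge1$. Let $\chi$ be a uniformly random proper $d$-edge-coloring of $G$, and let $\mathbf H$ denote entropy. We have
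$$\mathbf H\big(\chi|_{\Gamma_i}\ \big|\ \chi|_{G-\Gamma_i}\big)=\log Z-\mathbf H(\chi|_{G-\Gamma_i})\ge\log(Z/Z_{D_i}).$$
The sets $\Gamma_i$ are disjoint, and conditioning does not increase entropy. So the chain rule and \eqref{eq:local} give
$$\log Z=\mathbf H(\chi)\ge\sum_i\log(Z/Z_{D_i})\ge\frac{dn}2\left(\log\frac d{e^2}-O(\varepsilon\log^2n)\right).$$
The number of $1$-factorizations is $Z/d!$, and $\log d!$ is absorbed by the error term. Since $\varepsilon\log^2n\le d^{-2/C}=o(d^{-1/C})$, the theorem follows. \qed

\section{Proof of Proposition~\ref{prop:completion}}\label{sec:completion}

Lemma~\ref{lem:cover} confines the uncolored edges to a given vertex set. Lemma~\ref{lem:plant} produces a vertex set on which a smaller palette is almost entirely missing. Lemma~\ref{lem:reduce} combines the two to pass from one state to a better one, and we then iterate it.

\begin{lemma}\label{lem:cover}
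Suppose that the coloring is open for $Q$, and put $\pi=q^{-0.001}$. Let $U\subseteq D$ and $X\subseteq H[U]$. Suppose that every $w\in D\setminus U$ has $|S_w|=d_H(w)$ and at least $\pi q$ $H$-neighbors in $U$, and that every $u\in U$ has $|S_u|\ge d_{H-X}(u)+2\pi q$. Using $O(q^{0.1})$ shuffles and only colors of $Q$, we can whp reach a coloring whose uncolored graph is $X$ minus a graph of maximum degree $O(q^{0.2})$.
\end{lemma}
\begin{proof}
Let $h=\lceil q^{0.99}\rceil$ and $k=\lfloor\pi^2h/20\rfloor$. Each $w\in D\setminus U$ picks $h$ of its $H$-edges to $U$ at random. The resulting graph $Y$ has maximum degree at most $2h/\pi$ whp. Apply Lemma~\ref{lem:greedy} to $H-X-Y$. Then apply Lemma~\ref{lem:mix}, with $T$ ranging over the neighborhoods in $Y$. In the rest of the proof, $S_v$, $V_c$ and $p$ refer to this moment. Let $Y'$ be the uncolored part of $Y$. Then $|S_w|=d_{Y'}(w)=h-O(q^{0.2})$ for $w\in D\setminus U$, and $p_u\ge\pi$ for $u\in U$.

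For $w\in D\setminus U$, let $B_w$ be the bipartite graph between $N_{Y'}(w)$ and $S_w$ in which $u$ is joined to $c$ if $c\in S_u$. A perfect matching of $B_w$ is a way to color the remaining edges at $w$. The two conclusions of Lemma~\ref{lem:mix} show that $B_w$ has minimum degree at least $\pi h/2$.

We claim that $B_w$ still has a perfect matching after any subgraph of maximum degree at most $2k$ is deleted. Otherwise, by Hall's theorem, there are $I\subseteq N_{Y'}(w)$ and $J\subseteq S_w$ with $|I|+|J|>|S_w|$ and no remaining edge between them. The minimum degree forces $|I|,|J|\ge\pi h/4$. Since the coloring is mixed,
$$\sum_{c\in Q}\big(|V_c\cap I|-p(I)\big)^2=\sum_{u,u'\in I}\big(|S_u\cap S_{u'}|-p_up_{u'}q\big)=O(q^{0.9}|I|^2).$$
So only $O(q^{0.9}/\pi^2)<|J|$ colors have $|V_c\cap I|<\pi|I|/2$. Hence some $c\in J$ has at least $\pi^2h/8>2k$ neighbors in $I$ in $B_w$, a contradiction.

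Treat the vertices $w\in D\setminus U$ in turn. Delete from $B_w$ the pairs $uc$ used by earlier vertices, and stop if these form a graph of maximum degree more than $k$. Otherwise the claim gives $k$ edge-disjoint perfect matchings in what remains. Use one of them, chosen uniformly at random. Thus $w$ uses any given pair with conditional probability at most $1/k$.

It remains to bound the deleted degrees in $B_w$. Each earlier vertex $w'$ adds at most one to each of them. For $u\in N_{Y'}(w)$ and for $c\in S_w$, the conditional probabilities of doing so sum to at most
$$\frac1k\sum_{w'\in N_Y(u)\setminus\{w\}}|S_w\cap S_{w'}|\qquad\text{and}\qquad\frac1k\sum_{u\in N_Y(w)}|N_Y(u)\cap V_c|,$$
respectively. By Lemma~\ref{lem:mix}, both are $O(h^3/(\pi qk))=O(q^{0.983})$, while $k=\Theta(q^{0.988})$. By \eqref{eq:chernoff}, whp we never stop.
\end{proof}

In the next two lemmas we start from a $(q,\phi,\eta)$-state with $q^{-10^{-8}}\le\phi\le1/\log n$, so that $p_v=d_H(v)/q\ge\phi$. Put
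$$\alpha=10^{-4},\qquad\beta=10^{-6},\qquad q'=\lfloor q^{1-\alpha}\rfloor,\qquad\zeta=\phi^{20},\qquad\eta^*=\phi^{-22}\min(\eta,q^{-\beta}),$$
and choose the integer $r$ so that $\rho=2^{-r}\in[q^{-\alpha/2},2q^{-\alpha/2})$. Neighborhoods are taken in $H$.

\begin{lemma}\label{lem:plant}
By one shuffle and $O(e(H)\log n)$ swaps, we can whp reach a coloring with all colors balanced, and find a set $Q'\subseteq Q$ of size $q'$ and sets $L\subseteq U_0\subseteq D$, with the following properties.
\begin{enumerate}[(i)]
\item $H[U_0]$ is $(O(\zeta),\phi^2/5)$-good for some weights which are at most $1/(\rho\phi^2q)$. For each $c\in Q'$, so is $H[V_c]$, for some weights which are at most $2/(\phi^2q)$.
\item Every $v\in D$ has between $\phi^2\rho q/2$ and $2\rho q$ neighbors in $U_0$, and $O(\phi^{22}\rho q)$ neighbors in $L$.
\item Every $u\in U_0\setminus L$ misses all but at most $\eta^*q'$ colors of $Q'$.
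\item The coloring is open for $Q\setminus Q'$.
\end{enumerate}
\end{lemma}
\begin{proof}
In both cases below, $U_0$ contains each $v$ independently with probability $\rho p_v$, and $L$ consists of the vertices of $U_0$ which violate the bound in (iii). Then $\one_{U_0}-\rho p$ is a noise. So the statements about $U_0$ in (i) and (ii) follow from Lemmas~\ref{lem:noise} and~\ref{lem:sample}.

\medskip\noindent\emph{Case 1: $\eta\le q^{-\beta}$.} Shuffle $Q$, choose $Q'$ uniformly at random, and then choose $U_0$. Lemmas~\ref{lem:shuffle}(a) and~\ref{lem:sample} give (i). All lists have size at least $(1-2\eta)q$, which gives (iv).

Fix $v$. The numbers $|N(v)\setminus V_c|$, for $c\in Q$, have average at most $\eta q$. By Lemma~\ref{lem:shuffle}(a), each is at most $\eta q+q^{0.6}$. By \eqref{eq:chernoff}, their sum over $Q'$ is at most $3\eta qq'+q^{0.7}$. A neighbor of $v$ which violates (iii) contributes at least $\max(1,\eta^*q')$ to this sum. So there are $O(\phi^{22}q)$ such neighbors, and whp $O(\phi^{22}\rho q)$ of them lie in $U_0$.

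\medskip\noindent\emph{Case 2: $\eta>q^{-\beta}$.} Choose a random set $Q_0\subseteq Q$ of size $2^rq'\le q^{1-\alpha/2}$, and shuffle it. We will only touch colors of $Q_0$, so (iv) follows from (S3). We halve $Q_0$ in $r$ rounds, obtaining $Q_0\supset Q_1\supset\dots\supset Q_r=Q'$. Let $y_i(v)$ be the fraction of $Q_i$ which is missing at $v$ after round $i$. Whp $y_0(v)=p_v\pm q^{-0.4}$.

In round $i$, write $y=y_{i-1}$. Split $Q_{i-1}$ into ordered pairs $(a,b)$, so that each $v$ misses exactly one of $a,b$ for a fraction $2y(v)(1-y(v))\pm q^{-0.4}$ of the pairs. A random pairing has this property whp. Let $Q_i$ consist of the first colors of the pairs, and form links for each pair.

Every vertex now casts an independent uniform \emph{vote} in $\{\pm1\}$. If the votes at the ends of a link agree with its vector or with the negative of its vector, we swap the link if necessary so that its vector equals the votes. Every other link is swapped independently with probability $1/2$. Thus a vote $+1$ is a request to miss $a$ rather than $b$. Let $T_i$ be the set of vertices which voted $+1$ in all of the first $i$ rounds, with $T_0=D$. We obtain $U_0$ by keeping each $v\in T_r$ with probability $p_v$. Each round uses at most $e(H)$ swaps.

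Let $w_{ab}$ denote $\one_{V_a}-\one_{V_b}$ after the round. For a fixed pair, the links have disjoint ends and the rule is symmetric, so $w_{ab}$ is a noise given the past. The new vector $\one_{V_a}$ is the average of the old $\one_{V_a}$ and $\one_{V_b}$, plus $w_{ab}/2$. By induction, using Lemmas~\ref{lem:noise} and~\ref{lem:shuffle}(a), every $c\in Q'$ satisfies
$$\|(\one_{V_c}-y_0)/y_0\|_H=O\big(r\log n/(\phi\sqrt{\phi q})\big)\le q^{-0.4}.$$
Lemma~\ref{lem:sample} now gives (i).

It remains to control $L$. We have $y_i=y+\frac12\operatorname{avg}w_{ab}$, where the average is over the pairs. Given all votes, for $u\in T_i$ the values $w_{ab}(u)$ are independent with nonnegative means. So whp $y_i(u)\ge y(u)-q^{-0.4}$, and by induction $y_i\ge\phi/2$ on $T_i$. Also $y_i\le2y$. Put $\Phi_i=1/y_i-1$. Bounding $1/x$ by its chord on $[y(u),2y(u)]$, we get for $u\in T_i$ that
$$\Phi_i(u)\le\Phi_{i-1}(u)-\frac{y_i(u)-y(u)}{2y(u)^2}+O(q^{-0.4}\phi^{-2}).$$
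Fix $v$, and let $\Sigma_i=\Phi_i(N(v)\cap T_i)$. Then
$$\Sigma_i\le\operatorname{avg}\sum_{u\in N(v)\cap T_{i-1}}\one[u\text{ votes }{+1}]\left(\Phi_{i-1}(u)-\frac{w_{ab}(u)}{4y(u)^2}\right)+O(q^{0.6}\phi^{-2}).$$
For a fixed pair, group the terms of the inner sum by links. This gives at most $q$ independent terms of size $O(\phi^{-2})$, so whp the sum is within $q^{0.6}$ of its mean.

Suppose that $u$ is an end of a link and votes $+1$. With probability at least $1/8$, the other ends all vote for the same orientation of the link. So the conditional mean of $w_{ab}(u)$ is at least $1/8$. By the choice of the pairs, and since $\frac18\cdot\frac{2y(1-y)}{4y^2}=\frac1{16}\Phi_{i-1}$, we conclude that
$$\Sigma_i\le\tfrac12\cdot\tfrac{15}{16}\,\Sigma_{i-1}+q^{0.7}.$$
Now $\Sigma_0\le2q/\phi$ and $(15/16)^r\le\rho^{0.09}\le2q^{-4\beta}$. Hence $\Sigma_r\le\rho q^{1-\beta}$. Every $u\in L$ has $\Phi_r(u)\ge1-y_r(u)>\phi^{-22}q^{-\beta}$, so $v$ has at most $\phi^{22}\rho q$ neighbors in $L$.
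\end{proof}

\begin{lemma}\label{lem:reduce}
By $O(q^{0.1})$ shuffles and $O(e(H)\log n)$ moves, we can whp reach a $(q',\phi^3,\eta')$-state, where $\eta'=\phi^{-25}\min(\eta,q^{-\beta})$.
\end{lemma}
\begin{proof}
Note that $\eta'\le\zeta$. Apply Lemma~\ref{lem:plant}, and put $R=Q\setminus Q'$.

\medskip\noindent\emph{Step 1: the new vertex set.} Deleting $L$ from $H[U_0]$ costs each vertex weight $O(\zeta)$. All weighted degrees are still $1\pm O(\zeta)$, so the sizes of the two sides have ratio $1\pm O(\zeta)$. Delete a uniformly random subset of the larger side to make them equal, and call the remaining set $U$. By \eqref{eq:chernoff} and Lemma~\ref{lem:good}(a), whp $H[U]$ is $(O(\zeta),\phi^2/6)$-good, and every $v\in D$ has at least $\phi^2\rho q/3$ neighbors in $U$.

\medskip\noindent\emph{Step 2: using up $Q'$ outside $U$.} For each $c\in Q'$ independently, delete a uniformly random subset of the larger side of $V_c\cap U$ to obtain a set $U_c$ with $s(U_c)=0$. A given vertex is deleted with probability at most $2|U\setminus V_c|/|U|$. By (iii), these probabilities sum over $c$ to at most $2k$, where $k=\lfloor\eta^*q'\rfloor$. If $k=0$, then $U_c=U$ for all $c$. Otherwise, by \eqref{eq:chernoff}, each $u\in U$ lies in all but $5k+\log^2n$ of the sets $U_c$. In both cases it lies in all but at most $\eta'q'$ of them.

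Deleting $U_c$ from $H[V_c]$ costs each vertex weight at most $4\rho/\phi^2\le\zeta$. So $H[V_c\setminus U_c]$ is $(O(\zeta),\phi^2/6)$-good, and its sides are equal. Put $\Delta=\phi^2q/(2q')$. Offer each edge independently to at most one color, so that an edge of weight $x$ in $H[V_c\setminus U_c]$ is offered to $c$ with probability $\Delta x\le1/q'$. By Lemma~\ref{lem:good}(b) and (c), the edges offered to $c$ contain a perfect matching of $V_c\setminus U_c$. Color it with $c$.

Now $V_c=U_c$ for all $c\in Q'$. Each vertex has lost at most $q'\le\zeta\rho\phi^2q$ edges of $H$. Hence $H[U]$ is $(O(\zeta),\phi^2/7)$-good, and every $v\in D$ has at least $\phi^2\rho q/4$ neighbors in $U$. The coloring is still open for $R$.

\medskip\noindent\emph{Step 3: covering down to $U$.} Let $\sigma=\phi^{14}$. Apply Lemma~\ref{lem:good}(b) to $H[U]$ with $\Delta=(1+\sigma)q'$; the required probabilities are at most $2\zeta$. We obtain a graph $X$ on $U$ with degrees $(1+\sigma\pm O(\zeta))q'$, in which every cut has at least $(\phi^2q'/14)\min(|T|,|\overline T|)$ edges.

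A vertex of $D\setminus U$ misses only colors of $R$. A vertex $u\in U$ misses $(1\pm\zeta)q'$ colors of $Q'$, and so it misses $d_{H-X}(u)+(\sigma\pm O(\zeta))q'$ colors of $R$. Both $\sigma q'$ and $\phi^2\rho q/4$ exceed $q^{1-2\alpha}$, so Lemma~\ref{lem:cover} applies with the palette $R$. Afterwards the uncolored graph $X'$ is a $(2q',\phi^2/30)$-expander on $U$ with degrees $(1\pm2\sigma)q'$. Each of its vertices misses $(\sigma\pm O(\zeta))q'$ colors of $R$.

\medskip\noindent\emph{Step 4: using up $R$.} Put $\theta=\sigma q'/|R|$ and $\zeta_1=\phi^5$. Relative to $R$, we have $p_u=(1\pm o(\zeta_1))\theta$ on $U$. Shuffle $R$. By Lemmas~\ref{lem:shuffle}(a) and~\ref{lem:sample}, for each $c\in R$ the graph $X'[V_c]$ is $(O(\zeta_1),\Omega(\phi^4))$-good, with weights $(1\pm O(\zeta_1))/(\theta q')$. By Lemmas~\ref{lem:shuffle}(b) and~\ref{lem:good}(a), this remains true if we ignore the edges which are bad pairs.

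Offer every other edge of $X'$ independently to a uniformly random color from its list in $R$, which has size $(1\pm O(\zeta_1))\theta^2|R|$. For each $c$, this is the experiment of Lemma~\ref{lem:good}(b) with $\Delta=q'/(\theta|R|)=\phi^{-14}$, and $\zeta_1^2\Delta\ge\log^2n$. Since $c$ is balanced, the edges offered to it contain a perfect matching of $V_c$. Color this matching with $c$.

All missing colors now lie in $Q'$, and each $u\in U$ misses at least $(1-\eta')q'$ of them. So the uncolored graph on $U$ has degrees in $[(1-\eta')q',q']$, and its lists have size at least $q'/2$. In Step 4 each vertex lost at most $2\sigma q'$ edges, so this graph is a $(q',\phi^3)$-expander. All colors are still balanced.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:completion}]
Fix an integer $t$ with $(1-\alpha)^t\le\beta/2$, and let $\kappa$ be small in terms of $t$. Apply Lemma~\ref{lem:reduce} $t$ times. The palettes have size $d^{\Omega(1)}$ and the expansion parameters are at least $\phi^{3^t}\ge d^{-3^t\kappa}$, so its hypothesis holds each time. We reach a $(q_t,\phi^{3^t},\eta_t)$-state with
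$$q_t\le d^{\beta/2}\qquad\text{and}\qquad\eta_t\le\phi^{-25\cdot3^t}d^{-\beta}<1/q_t.$$
Its uncolored graph is therefore bipartite and $q_t$-regular, and all its vertices miss the same $q_t$ colors. By K\"onig's theorem, it can be properly colored with them.
\end{proof}

\section{Concluding remarks and open problems}\label{sec:end}

\begin{itemize}
\item The natural remaining question is whether every $d$-regular graph with a $1$-factorization has $((1+o(1))d/e^2)^{dn/2}$ of them as $d\to\infty$, with no restriction on $n$. Our proof does not show this. Apart from the union bounds, the restriction comes from Lemma~\ref{lem:pieces}, which needs $\varepsilon\ll1/\log n$, whereas the completion needs $\varepsilon\ge d^{-c}$ for a small constant $c$.
\item The proof of \eqref{eq:local} does not assume that $G$ has a $1$-factorization. So, in the range of Theorem~\ref{main} and for even $n$, every piece $D$ is a reducible configuration: $G$ has a $1$-factorization if and only if $G-\Gamma_D$ is $d$-edge-colorable.
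\item We have not optimized $C$. It would be interesting to know whether the error $d^{-1/C}$ can be reduced to $d^{-1+o(1)}$, as in the upper bound \eqref{eq:upper}.
\end{itemize}

\end{document}
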